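\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\numberwithin{equation}{section}

\begin{document}
\title{Serre's Rationality Problem for K\"ahler Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Serre asked whether the loop space of a simply connected finite complex has a rational Poincar\'e series. The answer is negative in general, already for closed $6$-manifolds. We prove that it is positive for every simply connected compact K\"ahler threefold. Unless the threefold has the rational cohomology of $\C P^3$, the series is the reciprocal of an explicit polynomial of degree at most four. This gives the ranks of all homotopy groups. No genericity or nonsingularity assumption is made on the cup product. The main step uses the Hodge index theorem to decompose the operation $m_3$ of an associated circle bundle into a zero part and Calabi--Yau potentials. As a second application, a graded Artinian Gorenstein algebra of socle degree three satisfying the Hodge--Riemann relations has a rational Poincar\'e series, and is Koszul whenever it is quadratic.
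\end{abstract}

\tableofcontents

\section{Introduction}

For a simply connected finite complex $X$, the series
$$P_{\Omega X}(t)=\sum_{j\geq0}\dim H_j(\Omega X;\Q)\,t^j$$
carries the same information as the ranks of the homotopy groups of $X$. Serre asked whether it is always a rational function, and Anick \cite{anick} found a counterexample. One may then ask which geometric structures force rationality.

For simply connected closed $4$-manifolds, and so for K\"ahler surfaces, the series is well known to be rational. In dimension six this fails. A simply connected closed $6$-manifold is formal by Miller's theorem \cite{miller}, so its series depends only on $b_3$ and on the cubic form
$$T(a,b,c)=\int_X abc,\qquad a,b,c\in H^2(X).$$
However, B\o gvad \cite{bogvad} constructed a Gorenstein algebra of socle degree three with transcendental Poincar\'e series, and by Wall \cite{wall} every rational cubic form is realized by such a manifold.

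Can this happen for a K\"ahler threefold? Some cases are covered by earlier work. Conca, Rossi and Valla \cite{crv} proved that the algebra of a generic cubic form is Koszul, and Henriques and \c{S}ega \cite{hs} proved rationality for short Gorenstein rings with an exact zero divisor. Amor\'os and Biswas \cite{ab} studied the rationally elliptic K\"ahler threefolds, and Huang \cite{huang} the loop spaces of $S^2$-bundles over $4$-manifolds. But the cubic forms of threefolds are often very special, because of exceptional divisors and fibrations, and to our knowledge the general case has been open. We settle it.

Following Harrison \cite{harrison}, the \emph{center} of $T$ is the algebra of endomorphisms $M$ with $T(Ma,b,c)=T(a,Mb,c)$ for all $a,b,c$. We denote its dimension by $\zeta$.

\begin{thm}\label{main}
Let $X$ be a simply connected compact K\"ahler threefold. Then $P_{\Omega X}(t)$ is rational. If $(b_2,b_3)=(1,0)$, it equals $(1+t)/(1-t^6)$. Otherwise
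\begin{equation}\label{formula}
P_{\Omega X}(t)=\frac{1}{1-b_2t+(b_2-b_3)t^2-\zeta t^3-(k-1)t^4},
\end{equation}
where $k$ is an integer depending only on $T$, with $0\leq 2k\leq b_2-\zeta$. If $\zeta=1$ and $b_2\geq2$, then $k=1$.
\end{thm}

In particular, the theorem applies to all Fano threefolds and all simply connected Calabi--Yau threefolds.

The K\"ahler condition enters only through the signature of one quadratic form. Let $T$ be a symmetric trilinear form on a finite-dimensional real vector space $V$. We call $u\in V$ a \emph{Hodge point} if $T(u,u,u)\neq0$ and $q=T(u,\cdot,\cdot)$ is definite on $u^\perp$. Such a point defines a commutative product and a $4$-linear form by
\begin{equation}\label{phi}
q(a\circ b,c)=T(a,b,c),\qquad
\Phi_u(a,b,c,d)=q\big((a\circ b)\circ c-a\circ(b\circ c),\,d\big).
\end{equation}
We call a form of this kind \emph{regular} if the algebra defined by its cubic derivatives has the standard resolution of a $3$-Calabi--Yau algebra (Definition \ref{regular}). The integer $k$ of Theorem \ref{main} is the number of summands in the following decomposition.

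\begin{thm}\label{decomp}
For a dense set of Hodge points $u$, the form $\Phi_u$ is a direct sum $0\oplus\Phi_1\oplus\cdots\oplus\Phi_k$, where $k\geq 0$ and every $\Phi_i$ is regular.
\end{thm}

The link with topology is the circle bundle with Euler class $u$. Zhou \cite{zhou} showed that an odd sphere bundle over a formal base has an $A_\infty$-minimal model with only $m_2$ and $m_3$, and used the associator in (\ref{phi}) to test formality of circle bundles. For a threefold, $m_3$ is exactly $\Phi_u$, which is a version of the Bianchi--Massey tensor of Crowley and Nordstr\"om \cite{cn}. Theorem \ref{decomp} makes the homology of the bar construction of this model computable.

The same computation has a consequence in commutative algebra. Without a Hodge point, both rationality \cite{bogvad} and the implication from quadratic to Koszul \cite{mss} fail.

\begin{cor}\label{gor}
Let $B=B_0\oplus\cdots\oplus B_3$ be a standard graded Gorenstein $\R$-algebra of socle degree three, with $n=\dim B_1\geq2$. Suppose that its cubic form has a Hodge point. Then
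$$\sum_i\dim\Tor_i^B(\R,\R)\,s^i=\frac1{1-ns+(n-\zeta+1)s^2-ks^3}.$$
Moreover, the following are equivalent: $B$ is Koszul; $B$ is quadratic; $\zeta=1$.
\end{cor}

Section 2 sets up potentials and the algebra of a cubic form. Section 3 proves Theorem \ref{decomp} by an induction on idempotents. Section 4 deduces Theorem \ref{main} and Corollary \ref{gor}. The induction relies on a criterion for regularity, whose proof is given in the Appendix.

\section{Preliminaries}

We write $H_M(t)$ for the Hilbert series of a graded vector space $M$. For a free product of connected graded algebras,
\begin{equation}\label{freeprod}
H_{E*F}^{-1}=H_E^{-1}+H_F^{-1}-1.
\end{equation}
We also use the following fact from \cite{anick2}. Let $M$ be positively graded and of finite type, and let $Q\subset M\otimes M$ be a graded subspace. Suppose that, for a lexicographic order, no basis element of $M$ is both the first letter of a leading word of $Q$ and the last letter of one. Then the quotient of the tensor algebra satisfies
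\begin{equation}\label{overlap}
H_{\mathsf T(M)/(Q)}^{-1}=1-H_M+H_Q.
\end{equation}

\subsection{Potentials}

The constructions of this subsection are standard for algebras defined by a twisted superpotential; see \cite{dv,ginzburg}.

\begin{defn}
A \textbf{potential} on a finite-dimensional real vector space $W$ is a $4$-linear form $\Phi$ such that
\begin{enumerate}[i)]
\item $\Phi(a,b,c,d)=-\Phi(b,c,d,a)$;
\item each $r_d=\Phi(\cdot,\cdot,\cdot,d)$ is a Lie element of $\mathsf T(W^*)$, where $W^*$ has degree one and brackets are graded commutators.
\end{enumerate}
Its algebra is $E(\Phi)=\mathsf T(W^*)/(r_d:d\in W)$. A vector $d$ is \textbf{null} if $r_d=0$.
\end{defn}

Restrictions and direct sums of potentials are potentials, and $E(\Phi\oplus\Phi')=E(\Phi)*E(\Phi')$.

\begin{lem}\label{nzd}
A nonzero element of $W^*$, or a nonzero symmetric element of $W^*\otimes W^*$, is not a zero divisor in $E(\Phi)$.
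\end{lem}

\begin{proof}
$E(\Phi)$ is the enveloping algebra of a graded Lie algebra with no quadratic relations. A nonzero symmetric tensor is a nonzero even Lie element, so it is not a zero divisor by the Poincar\'e--Birkhoff--Witt theorem. For $\xi\in W^*$, apply this to $\xi^2$.
\end{proof}

Let $m=\dim W\geq2$, let $w_j$ be a basis of $W$, and put $E=E(\Phi)$. Since $\sum r_{w_j}w_j^*=\Phi=-\sum w_j^*r_{w_j}$, there is a complex of right $E$-modules
\begin{equation}\label{complex}
0\to E\to W\otimes E\to W^*\otimes E\to E\to\R\to0,
\end{equation}
with maps $1\mapsto\sum w_j\otimes w_j^*$, $d\otimes1\mapsto r_d$ and $\xi\otimes1\mapsto\xi$. The generators of the four free modules have degrees $4,3,1,0$.

\begin{defn}\label{regular}
$\Phi$ is \textbf{regular} if $m\geq2$ and (\ref{complex}) is exact. It is \textbf{tame} if it is a direct sum of a zero potential and finitely many regular potentials.
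\end{defn}

A regular potential has no nonzero null vectors. So the zero summand of a tame potential is its space of null vectors.

\begin{lem}\label{hilb}
If $\Phi$ is regular, then $H_E=(1-mt+mt^3-t^4)^{-1}$. Conversely, if $m\geq2$ and $H_E\leq(1-mt+mt^3-t^4)^{-1}$ coefficientwise, then $\Phi$ is regular.
\end{lem}

\begin{proof}
By the presentation of $E$ and Lemma \ref{nzd}, the complex (\ref{complex}) can have homology only at $W\otimes E$. Call this homology $K$. Then $(1-mt+mt^3-t^4)H_E=1+H_K$. The inverse of $1-mt+mt^3-t^4=(1-t^2)(1-mt+t^2)$ has nonnegative coefficients and constant term $1$. Both claims follow.
\end{proof}

\subsection{Cubic forms with a Hodge point}

Let $u$ be a Hodge point of $(V,T)$, and let $n=\dim V$. Hodge points form an open set. Every subspace containing $u$ is nondegenerate for $q$ and has definite orthogonal complement. Every totally isotropic subspace has dimension at most one.

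Until Section 4 we write $ab$ for $a\circ b$. The unit is $1=u$. The operators $L_a(b)=ab$ are self-adjoint, and
$$\Phi_u(a,b,c,d)=q(ab,cd)-q(bc,ad).$$
This form is a potential. Condition i) is clear. For ii), let $D$ be the odd derivation of $\mathsf T(V^*)$ with $(D\xi)(a,b)=\xi(ab)$. It preserves Lie elements because $D\xi$ is symmetric, and $r_d=D^2q(\cdot,d)$.

A vector $c$ is null if and only if $L_c$ commutes with every $L_a$, and then $L_{ca}=L_cL_a$. We also call such vectors \emph{central}. They form an associative subalgebra. If $M$ lies in the center of $T$, then $q(Ma,b)=T(Mu,a,b)$, so $M=L_{Mu}$. It follows that $c\mapsto L_c$ identifies the central vectors with the center of $T$. In particular, the null space of $\Phi_u$ has dimension $\zeta$.

\section{Decomposition of the potential of a cubic form}

We will split $V$ along an idempotent into two smaller algebras and a module which couples them. The following criterion then merges the summands that are coupled.

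\subsection{A criterion for regularity}

Let $\Phi$ be a potential on $W=W'\oplus P$, where $W'=N\oplus W_1\oplus\cdots\oplus W_k$, $k\geq 0$ and $N,P\neq0$. For $a,b\in W'$ set
$$S(a,b)=\Phi(\cdot,\cdot,a,b)|_{P\times P}\in P^*\otimes P^*,\qquad \sigma(b)=S(\cdot,b)|_N.$$
An endomorphism $\Theta$ of $P^*$ acts on $S(a,b)$ through the first tensor factor.

\begin{thm}\label{crit}
Suppose that the following conditions hold.
\begin{enumerate}[(a)]
\item $\Phi(W',W',W',P)=0$, and $\Phi|_{W'}=0\oplus\Phi_1\oplus\cdots\oplus\Phi_k$ with $\Phi_i$ regular on $W_i$.
\item If $\Theta\in\End P^*$ and $C\in\End N$ satisfy $\Theta S(a,b)=S(a,Cb)$ for all $a,b\in N$, then $\Theta$ and $C$ are multiplication by the same scalar.
\item For each $i$, one of the following holds:
\begin{enumerate}[(1)]
\item $\sigma(W_i)\not\subset\sigma(N)$;
\item $\sigma(W_i)=0$, $S(W',W_i)\neq0$, and $S(a,b)=S(b,a)$ for $a,b\in W_i$.
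\end{enumerate}
\end{enumerate}
Then $\Phi$ is regular.
\end{thm}

The proof is in the Appendix. For $v\in V$, put $J_v=L_{v^2}-L_v^2$. This operator kills $1$ and $v$, and $\Phi_u(x,x',v,v)=q(x,J_vx')$.

\begin{cor}\label{jacobi}
If $n\geq3$ and some $J_v$ has rank $n-2$, then $\Phi_u$ is tame.
\end{cor}

\begin{proof}
Let $P$ be a complement of $\langle1,v\rangle$, and take $W'=N=\R v$. Condition (a) holds because $v^2v=vv^2$. Condition (b) holds because $S(v,v)$ is nondegenerate. So $\Phi_u$ is regular on $\R v\oplus P$, while $1$ is null.
\end{proof}

\subsection{Idempotents}

Let $e\neq0,1$ be an idempotent and put $z=1-e$. The operator $L_e$ preserves $\langle e,z\rangle$ and its definite orthogonal complement, so it is diagonalizable. We write
\begin{equation}\label{peirce}
V=Y\oplus Z\oplus P,\qquad Y=\ker L_z,\quad Z=\ker L_e,
\end{equation}
where $P$ is the sum of the other eigenspaces. This decomposition is orthogonal. Since $e^\perp\cap Y\subset u^\perp$ and $q(e,e)\neq0$, the vector $e$ is a Hodge point of $T|_Y$. Likewise $z$ is a Hodge point of $T|_Z$.

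The next lemma uses the variety of pairs with $T(y,z,\cdot)=0$, which is familiar from the study of Hessians of cubics; see for example \cite{bfp}.

\begin{lem}\label{generic}
There is an open dense set of Hodge points at which $\ker L_e$ is closed under multiplication for every idempotent $e$.
\end{lem}

We call these points \emph{general}.

\begin{proof}
Partition $\{(y,z):T(y,z,\cdot)=0\}$ into finitely many smooth semialgebraic manifolds on each of which $T(y,\cdot,\cdot)$ has constant rank. By Sard's theorem, the critical values of $(y,z)\mapsto y+z$ on these manifolds form a nowhere dense semialgebraic set. Take $u$ outside its closure.

For an idempotent $e$, the pair $(e,1-e)$ lies on one of these manifolds. Every $\delta\in V$ is $y'+z'$ for some tangent vector $(y',z')$ at this pair. The tangent equation $(1-L_e)y'+L_ez'=0$ becomes
$$(2L_e-1)y'=L_e\delta.$$
It is solvable for all $\delta$, so $1/2$ is not an eigenvalue of $L_e$, and the vectors $y'$ fill out $\im L_e$. Constancy of the rank gives $T(y',a,b)=0$ for $a,b\in\ker L_e$. Hence $ab\in(\im L_e)^\perp=\ker L_e$.
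\end{proof}

\begin{defn}
An idempotent $e\neq0,1$ is \textbf{admissible} if, in the notation of (\ref{peirce}),
\begin{enumerate}[i)]
\item $YZ=0$;
\item for every $b\in Y$, the form $T(b,\cdot,\cdot)|_P$ is a multiple of $T(e,\cdot,\cdot)|_P$;
\item $T(z,\cdot,\cdot)$ is definite on $P$.
\end{enumerate}
We allow $P=0$.
\end{defn}

To find such an idempotent we maximize a cubic on a sphere, a device known from submanifold geometry \cite{ejiri}.

\begin{lem}\label{exist}
At every Hodge point $u$, either there is an admissible idempotent, or there are Hodge points $\tilde u$ arbitrarily close to $u$ with $\Phi_{\tilde u}$ tame.
\end{lem}

\begin{proof}
If $n\leq2$, then $\Phi_u=0$. Assume $n\geq3$ and scale $T$ so that $q(1,1)=1$. On $u^\perp$ write $q=\epsilon\langle\cdot,\cdot\rangle$, where $\epsilon=\pm1$ and $\langle\cdot,\cdot\rangle$ is positive definite. Let $v$ maximize $g(x)=\epsilon T(x,x,x)$ on the unit sphere of $u^\perp$, and put $\lambda=g(v)\geq0$. The first derivative test gives
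$$v^2=\epsilon+\lambda v.$$
Thus $L_v$ preserves $U=u^\perp\cap v^\perp$. If $x\in U$ is a unit eigenvector with eigenvalue $\mu$, then
$$g(v\cos\tau+x\sin\tau)=\lambda+3\big(\mu-\tfrac\lambda2\big)\tau^2+g(x)\tau^3+O(\tau^4).$$
So $\mu\leq\lambda/2$, and equality forces $g(x)=0$. Let $\Delta=\lambda^2+4\epsilon$.

\medskip\noindent\textit{1) The case $\Delta>0$.}
Let $\mu_-<\mu_+$ be the roots of $\mu^2=\epsilon+\lambda\mu$. Then $e=(v-\mu_-)/(\mu_+-\mu_-)$ is an idempotent, and the eigenvalues of $L_e$ on $U$ are at most $1/2$. Hence $Y=\R e$, and $T(z,\cdot,\cdot)$ is definite on $U\supset P$. So $e$ is admissible.

\medskip\noindent\textit{2) The case $\Delta<0$.}
The eigenvalues $\epsilon+\lambda\mu-\mu^2$ of $J_v$ on $U$ are negative. Corollary \ref{jacobi} applies.

\medskip\noindent\textit{3) The case $\Delta=0$.}
Here $\epsilon=-1$ and $\lambda=2$, so $y=v-1$ satisfies $y^2=0$. Let $U_0\subset U$ be the eigenspace with $\mu=1$. Then $K=\ker L_y$ equals $\R y\oplus U_0$, and $T$ vanishes on $K\times K\times K$.

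If $U_0=U$, then $xx'=\langle x,x'\rangle y$ for $x,x'\in U$. The algebra $V=\R1\oplus K$ is then associative, and $\Phi_u=0$.

Otherwise $L_y$ has rank at least two. For $s\in V$ let $\beta_s=T(s,\cdot,\cdot)|_{U_0}$. The polynomial $\det\beta_s$ is nonzero at $s=u$, so it vanishes identically on only finitely many hyperplanes. The hyperplanes $T(\tilde u,y,\cdot)=0$ take infinitely many values as $\tilde u$ ranges over any neighborhood of $u$. Hence we can choose $\tilde u$ arbitrarily close to $u$, and $s$ with $T(\tilde u,y,s)=0$, such that $\beta_s$ and $\beta_{\tilde u}$ are nondegenerate. Adding an element of $U_0$ to $s$ does not change $\beta_s$. So we may arrange that $T(\tilde u,K,s)=0$.

Now use the product and the form $q$ defined by $\tilde u$. We still have $y^2=0$ and $\ker L_y=K$. Since $s\in K^\perp=\im L_y$, we have $s=yw$ for some $w$. The space $K\cap\im L_y$ is totally isotropic, so it equals $\R y$. Therefore $J_y=-L_y^2$ has kernel $\R1\oplus K$. Let $U_1$ be a complement of this kernel. On $U_1\oplus U_0$, the form $q(\cdot,J_{y+\tau w}\,\cdot)$ has matrix
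$$\begin{pmatrix}G+O(\tau)&O(\tau)\\ O(\tau)&2\tau\beta_s+O(\tau^2)\end{pmatrix}$$
with $G$ invertible. For small $\tau\neq0$ it has rank $n-2$, and Corollary \ref{jacobi} applies at $\tilde u$.
\end{proof}

Suppose that $u$ is general and $e$ is admissible. Then $V'=Y\oplus Z$ is a subalgebra, and it is the direct product of the algebras of $(T|_Y,e)$ and $(T|_Z,z)$. For $a\in V'$, the operator $L_a$ preserves $P$. We write $\ell_a=L_a|_P$. Both $\ell_e$ and $\ell_z=1-\ell_e$ are invertible. Let $N_Z$ denote the space of central vectors of $Z$.

\begin{lem}\label{rigid}
Suppose that $u$ is general, that $P\neq0$, and that $\dim P$ is minimal among admissible idempotents at $u$. If $c\in N_Z$ satisfies
$$\ell_{ca}=\ell_c\,\ell_z^{-1}\ell_a\quad\text{for all }a\in N_Z,$$
then $\ell_c$ is a multiple of $\ell_z$.
\end{lem}

\begin{proof}
The operators $\Lambda_a=\ell_z^{-1}\ell_a$ are self-adjoint for the definite form $T(z,\cdot,\cdot)|_P$. By hypothesis, $\Lambda_{h(c)}=h(\Lambda_c)$ for every polynomial $h$, where $c^0=z$.

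Suppose that $\Lambda_c$ is not scalar. It then has two distinct real eigenvalues. The Chinese remainder theorem gives an idempotent $f=h(c)\in N_Z$ such that $\Lambda_f$ is a projection different from $0$ and $1$. Put $f'=z-f$, $P_1=\ker\ell_{f'}$ and $P_2=\ker\ell_f$. Then $P=P_1\oplus P_2$, and both summands are nonzero. By Lemma \ref{generic}, the spaces
$$V_1=\ker L_{f'}=Y\oplus fZ\oplus P_1,\qquad V_2=\ker L_f=Y\oplus f'Z\oplus P_2$$
are closed under multiplication. They contain $e$, so $\ell_z$ preserves $P_1$ and $P_2$. As $T(z,P_1,P_2)=T(f+f',P_1,P_2)=0$, we obtain $P_1\perp P_2$.

Thus $V_1^\perp=f'Z\oplus P_2\subset V_2$ and $V_2^\perp=fZ\oplus P_1\subset V_1$. Since $V_1$ and $V_2$ are closed under multiplication, $T(V_1^\perp,V_2^\perp,\cdot)$ vanishes on each of them. They span $V$, so
$$(f'Z\oplus P_2)(fZ\oplus P_1)=0.$$

For the idempotent $1-f'$, the decomposition (\ref{peirce}) is $V=V_1\oplus f'Z\oplus P_2$. The last equation shows that $V_1\cdot f'Z=0$, and that $V_1$ acts on $P_2$ by multiples of $\ell_e$. On $P_2$ we have $L_{1-f'}=\ell_e$ and $L_{f'}=\ell_z$. So $1-f'$ is admissible, which contradicts the minimality of $\dim P$.
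\end{proof}

\subsection{Proof of Theorem \ref{decomp}}

We use induction on $n$. Let $O$ be a nonempty open set of general Hodge points. We must find $u\in O$ with $\Phi_u$ tame. By Lemma \ref{exist}, we may assume that some point of $O$ has an admissible idempotent. Choose $u\in O$ and an admissible $e$ with $\dim P$ as small as possible.

\medskip\noindent\textit{1) Making $Y$ and $Z$ tame.}
Let $\tilde e\in Y$ and $\tilde z\in Z$ be close to $e$ and $z$, and put $\tilde u=\tilde e+\tilde z\in O$. We have $T(Y,Z,V)=0$ and $T(V',V',P)=0$. So $\tilde e$ is an idempotent at $\tilde u$, and the forms $T(\tilde e,\cdot,\cdot)$ and $T(\tilde z,\cdot,\cdot)$ are block diagonal for (\ref{peirce}), with kernels $Z$ and $Y$. Thus $\tilde e$ has the same decomposition (\ref{peirce}) and is again admissible.

By induction we may therefore assume that the potentials of $Y$ and $Z$ are tame. Write $\Phi=\Phi_u$. Then
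$$V'=N\oplus W_1\oplus\cdots\oplus W_r,\qquad \Phi|_{V'}=0\oplus\Phi_1\oplus\cdots\oplus\Phi_r,$$
where $N=N_Y\oplus N_Z$ is the space of central vectors of $V'$ and the $\Phi_i$ are regular. If $P=0$ we are done. Assume $P\neq0$.

Since $V'$ is a subalgebra, $\Phi(V',V',V',P)=0$. Using $q$ to identify bilinear forms on $P$ with operators, we have
$$S(a,b)=\ell_{ab}-\ell_b\ell_a\qquad(a,b\in V').$$
The action on the first tensor factor becomes left multiplication by an operator. Put $\sigma(b)=S(\cdot,b)|_N$.

For $b=b_Y+b_Z\in V'$, admissibility gives $\ell_{b_Y}=\chi(b)\ell_e$ with $\chi$ linear. Set $\bar b=b_Z-\chi(b)z\in Z$. Then
\begin{equation}\label{bar}
\ell_b=\ell_{\bar b}+\chi(b),\qquad S(a,b)=\ell_{a\bar b}-\ell_{\bar b}\,\ell_a\quad(a\in Z),\qquad S(z,b)=\ell_{\bar b}\,\ell_e.
\end{equation}
In particular, $\sigma(b)=0$ implies that $\ell_b$ is the scalar $\chi(b)$.

\medskip\noindent\textit{2) The space $N_0=N\cap\ker\sigma$ is null in $V$.}
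Let $c\in N_0$. After subtracting a multiple of $1$, we have $\ell_c=0$. Then $\ell_{ac}=S(a,c)=0$ for $a\in N$, so the ideal $cN$ of $N$ annihilates $P$. We claim that $cV'$ also annihilates $P$. As $N$ is a finite-dimensional commutative associative algebra, we can write $c=fc+c_0$, where $f\in cN$ is idempotent and $c_0\in cN$ is nilpotent.

The operator $L_f$ is a projection on $V'$ and is zero on $P$. So $V$ is the orthogonal sum of $\ker L_{1-f}=fV'$ and $\ker L_f\supset P$. Both are closed under multiplication by Lemma \ref{generic}, and therefore they annihilate each other. Thus $fV'$ annihilates $P$.

Suppose that $c_0\neq0$. The operator $L_{c_0}$ on $V'$ is nilpotent and self-adjoint. The intersection of its kernel and image is totally isotropic, so it has exactly one Jordan block of size $j\geq2$, and its rank is $j-1$. Since $L_{c_0}^i=L_{c_0^i}$ on $V'$, the vectors $c_0,\ldots,c_0^{j-1}$ are linearly independent. They therefore span $c_0V'$, so $c_0V'\subset cN$. This proves the claim.

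It follows that $T(ca,b,b')$ depends only on the $V'$-components of $a,b,b'\in V$. It is symmetric in these arguments, because $c$ is central in $V'$. So $c$ is central in $V$.

\medskip\noindent\textit{3) Splitting off the uncoupled summands.}
We may replace $W_i$ by the graph of any linear map $W_i\to N$. Whenever $\sigma(W_i)\subset\sigma(N)$, use this freedom to arrange that $\sigma(W_i)=0$. Replacing $b$ by $b-\chi(b)1$, arrange also that $\ell_b=0$ for $b\in W_i$. Then
$$S(a,b)=\ell_{ab}\qquad(a\in V',\ b\in W_i),$$
which is symmetric on $W_i\times W_i$.

If moreover $S(V',W_i)=0$, then both $W_i$ and $VW_i=V'W_i$ annihilate $P$. In that case $\Phi$ vanishes whenever one argument is in $W_i$ and another is in $P$. So $\Phi_i$ is a direct summand of $\Phi$.

Let $I$ be the set of indices that are not split off in this way, and write $N=N_0\oplus N_1$. We have $N_1\neq0$, since $S(z,z)=\ell_z\ell_e\neq0$. It remains to show that $\Phi$ is regular on
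$$N_1\oplus\bigoplus_{i\in I}W_i\oplus P.$$
Conditions (a) and (c) of Theorem \ref{crit} hold for this space by construction.

\medskip\noindent\textit{4) Verifying condition (b).}
Suppose that $\Theta S(a,b)=S(a,Cb)$ on $N_1\times N_1$. Extend $C$ by zero on $N_0$. By Step 2, the identity then holds on $N\times N$. Put $c=\overline{Cz}\in N_Z$. Taking $b=z$ and using (\ref{bar}) gives
$$\Theta\,\ell_e\ell_a=\ell_{ac}-\ell_c\ell_a\qquad(a\in N_Z).$$
For $a=z$ this says $\Theta=\ell_c\ell_z^{-1}$. Substituting back, we get $\ell_{ac}=\ell_c\ell_z^{-1}\ell_a$. By Lemma \ref{rigid}, $\Theta$ is a scalar $\alpha$. Then $\sigma(Cb-\alpha b)=0$ for $b\in N_1$, so $C=\alpha$ on $N_1$.

Theorem \ref{crit} now applies, and $\Phi_u$ is tame. \qed

\begin{lem}\label{kone}
If $n\geq2$, $\zeta=1$ and $\Phi_u$ is tame, then $k=1$.
\end{lem}

\begin{proof}
Clearly $k\geq1$. If $k\geq2$, write $V=\R1\oplus W_1\oplus W_2$, where $\Phi_u$ is a direct sum and is nonzero on both $W_1$ and $W_2$. For $a,a'\in W_1$ and $b,b'\in W_2$, the vanishing of the mixed terms gives $L_aL_b=L_{ab}=L_bL_a$. Since $ab\in\R1\oplus W_1\oplus W_2$,
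$$[L_{a'},L_a][L_b,L_{b'}]=\big[[L_{a'},L_{ab}],L_{b'}\big]=0.$$
Also $\Phi_u(a,x,a',x')=q([L_{a'},L_a]x,x')$, so commutators of both kinds can be nonzero. Hence the ideal $J$ generated by the images of all $[L_{a'},L_a]$ is nonzero. It is proper, because every $[L_b,L_{b'}]$ kills it.

The space $J^\perp$ is an ideal too. If $J\cap J^\perp=0$, the orthogonal projection onto $J$ is a nonscalar element of the center of $T$. Otherwise $J\cap J^\perp$ is a line $\R y$. Then $L_y$ is a nonzero multiple of $q(y,\cdot)y$ and commutes with every $L_a$. Both cases contradict $\zeta=1$.
\end{proof}

\section{Loop space homology of K\"ahler threefolds}

Let $X$ be a simply connected compact K\"ahler threefold, and put $A=H^*(X;\C)$. When $h^{2,0}\neq0$, a K\"ahler class need not be a Hodge point of $H^2(X;\R)$. We use instead the real form
$$V=H^{1,1}_\R\oplus\sqrt{-1}\,\big(H^{2,0}\oplus H^{0,2}\big)_\R$$
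of $A^2$. For reasons of type, $T$ vanishes when an odd number of its arguments lie in the second summand and the others in the first. So $T$ is real on $V$. By the Hodge--Riemann relations, the form $q$ of a K\"ahler class is negative definite on the primitive part of the first summand and on the second summand. Thus a K\"ahler class is a Hodge point of $V$.

Fix a Hodge point $u\in V$ as in Theorem \ref{decomp}. On $W=u^\perp\otimes\C$ we have
$$\Phi_u=0\oplus\Phi_1\oplus\cdots\oplus\Phi_k,$$
with summands of dimensions $m_0=\zeta-1$ and $m_1,\ldots,m_k\geq2$. Their total dimension is $m=b_2-1$. In particular $2k\leq b_2-\zeta$. From now on all algebras are complex, and juxtaposition in $A$ means the cup product.

\subsection{Minimal model of the circle bundle}

Let $A[\theta]=A\oplus\theta A$, with $|\theta|=1$ and $d\theta=u$. This is the algebraic model of a circle bundle, and it makes sense whether or not $u$ is integral.

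As $X$ is formal, $P_{\Omega X}$ is the Hilbert series of the cohomology of the bar construction of $A$. This series is determined by the degrees of the generators of the Sullivan minimal model \cite{fht}. The minimal model of $A[\theta]$ is obtained from that of $A$ by setting the generator $u$ equal to zero. Therefore
\begin{equation}\label{circle}
P_{\Omega X}(t)=(1+t)\,H_{H_*(\Gamma)}(t),
\end{equation}
where $\Gamma$ is the graded dual of the bar construction of an $A_\infty$-minimal model of $A[\theta]$. We use the model of \cite[Theorem 4.3]{zhou}, which we recall in the present case.

\begin{lem}\label{model}
Let $w_j$ be a basis of $W$. Then $\Gamma$ is the free algebra on generators $x_j=w_j^*$, $\rho_j$, $\alpha_l$, $\beta_l$, $\eta$ of degrees $1,4,2,3,6$, where $1\leq j\leq m$ and $1\leq l\leq b_3$. Its differential vanishes on $x_j,\alpha_l,\beta_l$, and
$$d\rho_j=r_{w_j},\qquad d\eta=\sum_j[x_j,\rho_j]+\sum_l[\alpha_l,\beta_l].$$
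\end{lem}

\begin{proof}
The reduced cohomology of $A[\theta]$ is represented by
$$W,\quad A^3,\quad\theta A^3,\quad\theta uW,\quad\theta A^6,$$
in degrees $2,3,4,5,7$. Define a contracting homotopy by $h(ua)=\theta a$ for $a\in A^0\oplus A^2\oplus\C u^2$, and $h=0$ on $A^0\oplus W\oplus A^3\oplus\theta A$. It takes values in the square-zero ideal $\theta A$ and vanishes on that ideal. So in the homotopy transfer formula, every tree with at least two internal edges contributes zero. Thus all operations of arity at least four vanish.

On reduced cohomology, the product consists of the two perfect pairings into $\theta A^6$. The ternary operation vanishes if an argument lies in $\theta A$. It also vanishes if an argument lies in $A^3$. For degree reasons only the case of two arguments in $A^3$ and one in $W$ needs checking, and there it follows from $A^5=0$ and $u^2W=0$. Finally, for $a,b,c\in W$ the ternary operation is
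$$\pm\theta\big((a\circ b)c-a(b\circ c)\big).$$
Its pairing with $d\in W$ is $\pm\Phi_u(a,b,c,d)$. Dualizing and rescaling the generators gives the statement.
\end{proof}

\subsection{The Poincar\'e series}

Choose the basis $w_j$ compatibly with the decomposition of $W$. For $1\leq i\leq k$, let $F_i\subset\Gamma$ be generated by the $x_j,\rho_j$ of the $i$-th summand. Let $F_0$ be generated by the $x_j,\rho_j$ of the zero summand and by all $\alpha_l,\beta_l$. Then $F_0$ has zero differential, and
$$\Gamma=F_0*\cdots*F_k*\C\langle\eta\rangle,\qquad d\eta=\omega_0+\cdots+\omega_k,$$
where $\omega_i\in F_i$ is a cycle of degree five. If $F_0=\C$, we omit the index $0$. This is the algebraic form of a connected sum, and the next lemma is an instance of the inertness studied by Halperin and Lemaire \cite{hl}.

\begin{lem}\label{homology}
If $(b_2,b_3)\neq(1,0)$, then $H_*(\Gamma)$ has the same Hilbert series as
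\begin{equation}\label{E1}
F_0/(\omega_0)*E(\Phi_1)*\cdots*E(\Phi_k)*\Big(\C\langle\omega_i\rangle\big/\big(\textstyle\sum\omega_i\big)\Big).
\end{equation}
\end{lem}

\begin{proof}
Filter $\Gamma$ by the powers of the differential ideal generated by $\eta$ and the $\omega_i$. The filtration is finite in each degree. There is a natural surjection of differential graded algebras
$$F_0/(\omega_0)*\cdots*F_k/(\omega_k)*\C\langle\omega_i,\eta\rangle\longrightarrow\operatorname{gr}\Gamma .$$
Each $\omega_i$ has a leading word consisting of two different letters. By (\ref{freeprod}) and (\ref{overlap}) the two sides have the same Hilbert series, so the map is an isomorphism.

Fix $i\geq1$, and let $D=F_i*\C\langle\eta\rangle$ with $d\eta=\omega_i$. The same filtration shows that $D\to F_i/(\omega_i)$ is a quasi-isomorphism. We claim that $H_*(D)=E(\Phi_i)$.

Give $x,\rho,\eta$ the auxiliary degrees $0,1,2$ and the weights $1,3,4$. The differential preserves weight, and the homology in auxiliary degree zero is $E=E(\Phi_i)$. Filter the augmentation ideal of $D$ by the auxiliary degree of the first letter. The first page of the spectral sequence is the tensor product of the space of generators with $H_*(D)$. Suppose that there is homology in positive auxiliary degree, and consider the least weight in which it occurs. In this weight the first page is the part $E\to W_i\otimes E\to W_i^*\otimes E$ of (\ref{complex}), up to signs. By regularity it is exact in auxiliary degrees one and two. This contradiction proves the claim.

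Homology commutes with free products, so $H_*(\operatorname{gr}\Gamma)$ is (\ref{E1}). This algebra is generated by the $x_j$, the $\omega_i$ and the generators of $F_0$, all of which are cycles in $\Gamma$. Hence the multiplicative spectral sequence degenerates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $(b_2,b_3)=(1,0)$, then $\Gamma=\C\langle\eta\rangle$, and (\ref{circle}) gives $(1+t)/(1-t^6)$. Assume that this is not the case. When $F_0\neq\C$, formula (\ref{overlap}) gives
$$H_{F_0/(\omega_0)}^{-1}=1-m_0(t+t^4)-b_3(t^2+t^3)+t^5,$$
and the last factor of (\ref{E1}) is free on $k$ generators of degree five. When $F_0=\C$, that factor is free on $k-1$ generators. In both cases Lemma \ref{hilb} and (\ref{freeprod}) give
$$H_{H_*(\Gamma)}^{-1}=1-mt-b_3t^2+(m-m_0-b_3)t^3-(k+m_0)t^4-(k-1)t^5.$$
With $m=b_2-1$ and $m_0=\zeta-1$, the right-hand side equals
$$(1+t)\big(1-b_2t+(b_2-b_3)t^2-\zeta t^3-(k-1)t^4\big).$$
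Now (\ref{circle}) gives (\ref{formula}). The same computation applies to the even part of $A$, which is determined by $T$. So $k$ depends only on $T$. The last assertion is Lemma \ref{kone}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gor}]
Apply the argument above to $A=B\otimes\C$, with $B_j$ placed in degree $2j$. Give $B_j$ weight $j$ and $\theta$ weight one. All the constructions preserve weight. A class of degree $p$ and weight $j$ corresponds to $\Tor^B_{2j-p}(\R,\R)_j$. The elements $x,\rho,\omega_i$ have weights $1,3,4$. Therefore $\sum\dim\Tor_i^B(\R,\R)_j\,s^iw^j$ equals
$$\frac{1+sw}{1-msw+(m-m_0)s^3w^3-ks^4w^4-m_0s^2w^3-(k-1)s^3w^4}.$$
Setting $w=1$ gives the stated formula. The coefficient of $s^2w^3$ is $m_0=\zeta-1$, so $\zeta=1$ if $B$ is quadratic. If $\zeta=1$, then $k=1$ by Lemma \ref{kone}. The series then depends only on $sw$, so $B$ is Koszul. Finally, Koszul algebras are quadratic.
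\end{proof}

\begin{ex}
For $(\C P^1)^3$ we have $\zeta=k=1$, and (\ref{formula}) gives $(1-t)^{-3}$. For $\C P^1\times\C P^2$ we have $\zeta=2$ and $k=0$, and it gives $(1-t)^{-2}(1+t^2)^{-1}$. For the blow-up of $\C P^3$ at $n-1\geq1$ points, the cubic form is a sum of $n$ cubes. Thus $\zeta=n$, $k=0$, and
$$P_{\Omega X}^{-1}=1-nt+nt^2-nt^3+t^4.$$
\end{ex}

\appendix
\section{Proof of Theorem \ref{crit}}

We bound the Hilbert series of $E(\Phi)$ from above by passing to initial forms, and then apply Lemma \ref{hilb}.

\begin{proof}
Choose bases of $N,W_1,\ldots,W_k$. Sums over a space are taken over its chosen basis. Put
$$E_i=E(\Phi_i),\qquad E'=E(\Phi|_{W'})=\mathsf T(N^*)*E_1*\cdots*E_k.$$
In the free right $E'$-module $P^*\otimes P^*\otimes E'$, define
$$S=\sum_{a,b\in W'}S(a,b)\,a^*b^*,\qquad
S_c=\sum_{a\in W'}S(a,c)\,a^*,\qquad
S^{(i)}=\sum_{a\in W',\,b\in W_i}S(a,b)\,a^*b^*,$$
where $c$ runs over the basis of $N$. These elements satisfy
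\begin{equation}\label{trivial}
S-\sum_{c\in N}S_c\,c^*-\sum_iS^{(i)}=0.
\end{equation}
Let $\Theta_\gamma$ be a basis of $\End P^*$.

\medskip\noindent\textit{1) The relation (\ref{trivial}) generates all right $E'$-linear relations among the elements $\Theta_\gamma S$, $S_c$ and $S^{(i)}$.}

Suppose that
\begin{equation}\label{syz}
\sum_\gamma\Theta_\gamma S\,f_\gamma+\sum_cS_c\,g_c+\sum_iS^{(i)}h_i=0,\qquad f_\gamma,g_c,h_i\in E'.
\end{equation}
The normal form in a free product gives
\begin{equation}\label{first}
E'=\R\oplus\bigoplus_{a\in N}a^*E'\oplus\bigoplus_iE_i^+E',
\end{equation}
where $E_i^+$ is the augmentation ideal. Take the component of (\ref{syz}) in $a^*E'$ and cancel $a^*$. For each $a\in N$ we get
\begin{equation}\label{syz2}
\sum_{\gamma}\sum_{b\in W'}\Theta_\gamma S(a,b)\,b^*f_\gamma+\sum_cS(a,c)\,g_c+\sum_i\sum_{b\in W_i}S(a,b)\,b^*h_i=0.
\end{equation}

Condition (b) with $\Theta=0$ shows that $\sigma$ is injective on $N$. So the $g_c$ have no constant terms. Write $g_c=\sum_{b\in N}b^*g_{bc}+\sum_ig_c^{(i)}$ according to (\ref{first}). The component of (\ref{syz2}) in $b^*E'$ gives
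$$\sum_\gamma\Theta_\gamma S(a,b)f_\gamma+\sum_cS(a,c)g_{bc}=0\qquad(a,b\in N).$$
Apply an arbitrary linear functional on $E'$ and use (b). It follows that $\sum\Theta_\gamma\otimes f_\gamma=\mathrm{id}\otimes f$ and $g_{bc}=-\delta_{bc}f$ for some $f\in E'$. After subtracting (\ref{trivial}) multiplied by $f$, we may assume that all $f_\gamma$ and $g_{bc}$ vanish.

The component of (\ref{syz2}) in $E_i^+E'$ is now
$$\sum_c\sigma(c)\,g_c^{(i)}+\sum_{b\in W_i}\sigma(b)\,b^*h_i=0.$$
In case (c)(1), apply a functional which kills $\sigma(N)$ but not $\sigma(W_i)$. This gives $\xi h_i=0$ for a nonzero $\xi\in W_i^*$, so $h_i=0$ by Lemma \ref{nzd}. In case (c)(2), the second sum is already zero. In both cases $g_c^{(i)}=0$. Hence all $g_c$ vanish, and (\ref{syz}) reads $\sum_iS^{(i)}h_i=0$.

Write $S^{(i)}=\sum_jS^{(ji)}$ for the indices $i$ of type (2), where $S^{(ji)}$ is the part with $a\in W_j$. There is no part with $a\in N$, since $\sigma(W_i)=0$. We have $E_j^+E'=E_j^+\otimes D_j$, where $D_j$ is the sum of the other summands in (\ref{first}). The entries of $S^{(jj)}h_j$ lie in $(E_j)_{\geq2}\otimes D_j$. For $i\neq j$, the entries of $S^{(ji)}h_i$ lie in $W_j^*\otimes E_i^+E'$. These spaces are independent, so every $S^{(ji)}h_i$ is zero.

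For each $i$ of type (2), some $S^{(ji)}$ is nonzero. If $j\neq i$, we again get $\xi h_i=0$ with $0\neq\xi\in W_i^*$. If $j=i$, a nonzero symmetric tensor kills $h_i$. Lemma \ref{nzd} gives $h_i=0$ in either case. This completes Step 1.

\medskip\noindent\textit{2) Initial forms.}

Decompose $\mathsf T(W^*)$ according to patterns, which are words in the two symbols $P^*$ and $W'^*$. Among patterns of the same length, declare one with fewer symbols $P^*$ to be larger. Break ties lexicographically, with $P^*>W'^*$. This order is compatible with concatenation. The initial form of a homogeneous tensor is its nonzero component of largest pattern. The initial forms of the elements of the ideal $(r_d)$ span an ideal with the same Hilbert series.

By (a) and the cyclic symmetry of $\Phi$, this initial ideal contains the following elements.
\begin{enumerate}[i)]
\item The relations of $E'$. They come from $r_d$ with $d\in W_i$.
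\item For $x\in P$, the row of $S$ obtained by evaluating its first tensor factor at $x$. It comes from $-r_x$, since $\Phi(x',a,b,x)=-\Phi(x,x',a,b)$.
\item The elements $S_c$. They come from $r_c$, which has no component with fewer than two symbols $P^*$.
\item The elements $S^{(i)}$. They come from $\sum_{d\in W_i}(r_dd^*+d^*r_d)$. Indeed, if $\pi_i$ is the projection onto $W_i$, this tensor is
$$\Phi(a,b,c,\pi_id)-\Phi(\pi_ia,b,c,d).$$
Its components with fewer than two symbols $P^*$ vanish, and its component of pattern $P^*P^*W'^*W'^*$ is $S^{(i)}$.
\end{enumerate}
Let $\widehat E$ be the quotient of $\mathsf T(W^*)$ by these elements. Then $H_{E(\Phi)}\leq H_{\widehat E}$.

\medskip\noindent\textit{3) Counting.}

Let $M$ be the quotient of the right module $P^*\otimes E'$ by the submodule generated by the rows of $S$. Let $Q\subset P^*\otimes M$ be the submodule generated by the images of the $S_c$ and $S^{(i)}$. Since
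$$E'*\mathsf T(P^*)=\bigoplus_{j\geq0}E'\otimes(P^*\otimes E')^{\otimes j},$$
we have $\widehat E\cong E'\otimes\mathsf T(M)/(Q)$ as graded vector spaces. Here $Q\subset M_1\otimes M_{\geq2}$, so (\ref{overlap}) applies and
$$H_{\widehat E}^{-1}=H_{E'}^{-1}\,(1-H_M+H_Q).$$

Put $p=\dim P$, $\nu=\dim N$ and $m'=\dim W'$. Because $N\neq0$, every nonzero multiple of (\ref{trivial}) involves some $S_c$. So Step 1 shows that the rows of $S$ are independent over $E'$, and that the relations among the generators of $Q$ form a free module on one generator of degree four. Thus
$$H_M=p(t-t^3)H_{E'},\qquad H_Q=\big(\nu t^3+(k-1)t^4\big)H_{E'}.$$
By (\ref{freeprod}) and Lemma \ref{hilb},
$$H_{E'}^{-1}=1-m't+(m'-\nu)t^3-kt^4.$$
Combining these formulas, we get
$$H_{\widehat E}^{-1}=1-(m'+p)t+(m'+p)t^3-t^4.$$
As $m'+p=\dim W\geq2$, Lemma \ref{hilb} shows that $\Phi$ is regular.
\end{proof}

\begin{thebibliography}{99}

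\bibitem{ab} J. Amor\'os and I. Biswas, \emph{Compact K\"ahler manifolds with elliptic homotopy type}, arXiv:0901.3211.

\bibitem{anick} D. Anick, \emph{A counterexample to a conjecture of Serre}, Ann. of Math. 115 (1982), 1--33.

\bibitem{anick2} D. Anick, \emph{Non-commutative graded algebras and their Hilbert series}, J. Algebra 78 (1982), 120--140.

\bibitem{bogvad} R. B\o gvad, \emph{Gorenstein rings with transcendental Poincar\'e-series}, Math. Scand. 53 (1983), 5--15.

\bibitem{bfp} D. Bricalli, F. Favale and G. P. Pirola, \emph{On the Hessian of cubic hypersurfaces}, Int. Math. Res. Not. (2024).

\bibitem{crv} A. Conca, M. E. Rossi and G. Valla, \emph{Gr\"obner flags and Gorenstein algebras}, Compositio Math. 129 (2001), 95--121.

\bibitem{cn} D. Crowley and J. Nordstr\"om, \emph{The rational homotopy type of $(n-1)$-connected manifolds of dimension up to $5n-3$}, J. Topol. 13 (2020), 539--575.

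\bibitem{dv} M. Dubois-Violette, \emph{Multilinear forms and graded algebras}, J. Algebra 317 (2007), 198--225.

\bibitem{ejiri} N. Ejiri, \emph{Totally real minimal immersions of $n$-dimensional real space forms into $n$-dimensional complex space forms}, Proc. Amer. Math. Soc. 84 (1982), 243--246.

\bibitem{fht} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Rational Homotopy Theory}, Graduate Texts in Mathematics 205, Springer, 2001.

\bibitem{ginzburg} V. Ginzburg, \emph{Calabi--Yau algebras}, arXiv:math/0612139.

\bibitem{hl} S. Halperin and J.-M. Lemaire, \emph{Suites inertes dans les alg\`ebres de Lie gradu\'ees}, Math. Scand. 61 (1987), 39--67.

\bibitem{harrison} D. K. Harrison, \emph{A Grothendieck ring of higher degree forms}, J. Algebra 35 (1975), 123--138.

\bibitem{hs} I. B. Henriques and L. M. \c{S}ega, \emph{Free resolutions over short Gorenstein local rings}, Math. Z. 267 (2011), 645--663.

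\bibitem{huang} R. Huang, \emph{Loop homotopy of $6$-manifolds over $4$-manifolds}, arXiv:2105.03881.

\bibitem{mss} M. Mastroeni, H. Schenck and M. Stillman, \emph{Quadratic Gorenstein rings and the Koszul property I}, arXiv:1903.08265.

\bibitem{miller} T. J. Miller, \emph{On the formality of $k-1$ connected compact manifolds of dimension less than or equal to $4k-2$}, Illinois J. Math. 23 (1979), 253--258.

\bibitem{wall} C. T. C. Wall, \emph{Classification problems in differential topology V. On certain $6$-manifolds}, Invent. Math. 1 (1966), 355--374.

\bibitem{zhou} J. Zhou, \emph{$A_\infty$-minimal model on differential graded algebras}, arXiv preprint, 2019.

\end{thebibliography}
\end{document}
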